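\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mult}{mult}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
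\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}

\title[Polarizations and the Cone Conjecture in any Characteristic]{Polarizations and the Cone Conjecture for\\ Calabi--Yau Varieties in any Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth projective variety with torsion canonical bundle has, up to automorphisms, only finitely many polarizations of each degree, in any dimension and any characteristic. Hence, up to finite index, every integral symmetry of its nef cone and intersection form comes from an automorphism, and the Morrison--Kawamata cone conjecture is equivalent to a numerical property. The proof replaces periods by a bound on heights.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a \emph{Calabi--Yau variety} of dimension $n$ over an algebraically closed field $k$. By this we mean a smooth connected projective variety whose canonical bundle is torsion. In Morrison's form, the cone conjecture asks for a rational polyhedral fundamental domain for $\Aut(X)$ on the cone $\Nef^+(X)$ spanned by the integral nef classes. A proof has two tasks: to control the shape of the nef cone, and to produce automorphisms. For complex K3 and Enriques surfaces \cite{Ste85,Nam85} and for hyperk\"ahler manifolds \cite{MY15,AV17}, the automorphisms come from a Torelli theorem. For arbitrary complex Calabi--Yau varieties, Serebrennikov \cite{Ser26} recently used period maps to show that the polarizations of a given degree form finitely many orbits. This extends results of Narasimhan--Nori \cite{NN81}, Sterk \cite{Ste85} and Szendr\H{o}i \cite{Sze99}.

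In positive characteristic, automorphisms have been produced case by case. For abelian varieties they come from the endomorphism ring \cite{PS12}. For K3 surfaces in odd characteristic they come from a lift or from the crystalline Torelli theorem \cite{LM18}. Brandhorst, Martin and Schnieders \cite{BMS26} treat Enriques surfaces in every characteristic by means of double covers, and they suggest that Galois covers might replace Torelli theorems for some Calabi--Yau varieties of higher dimension.

We show that the required automorphisms exist on every Calabi--Yau variety. No lift, Torelli theorem or Galois cover is needed, and the variety may be supersingular or uniruled.

\begin{theorem}\label{thm:main}
Let $X$ be a Calabi--Yau variety of dimension $n$ over an algebraically closed field of any characteristic, and let $d>0$. Then $\Aut(X)$ has finitely many orbits on the ample classes $L\in\Num(X)$ with $L^n\le d$.

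More generally, there are only finitely many isomorphism classes of pairs $(X',L')$, where $X'$ is a Calabi--Yau variety birational to $X$ and $L'\in\Num(X')$ is ample with $L'^n\le d$.
\end{theorem}

Let $\Aut^*(X)$ be the image of $\Aut(X)$ in $\GL(\Num(X))$. It lies in the group $G_X$ of all lattice automorphisms that preserve the nef cone and the form $\alpha\mapsto\alpha^n$.

\begin{theorem}\label{thm:cone}
Let $X$ be as in Theorem \ref{thm:main}. Then $\Aut^*(X)$ has finite index in $G_X$. Moreover, the following are equivalent.
\begin{enumerate}
\item[(a)] $\Aut^*(X)$ has a rational polyhedral fundamental domain on $\Nef^+(X)$.
\item[(b)] There is a constant $c>0$ such that for every ample real class $\alpha$ there is a nonzero nef class $N\in\Num(X)$ for which $\alpha-c\,(\alpha^n)^{1/n}N$ is nef.
\end{enumerate}
\end{theorem}

We call (b) the \emph{Hermite property}, after Hermite's bound for the shortest vector of a lattice. It makes sense for any projective variety. It does not mention automorphisms, and it depends only on $\Num(X)_\QQ$, the nef cone, and the intersection form up to a scalar. Unlike automorphisms, it descends along inseparable morphisms.

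\begin{corollary}\label{cor:quotients}
Let $Y=A\times S_1\times\dots\times S_m\times Z$, where $A$ is an abelian variety, each $S_i$ is a K3 or Enriques surface, and $Z$ is a smooth projective toric variety. Any of the factors may be absent. If a Calabi--Yau variety $X$ is the image of $Y$ under a finite morphism, separable or not, then $\Aut^*(X)$ has a rational polyhedral fundamental domain on the effective nef cone $\Nef^e(X)$. In particular, $\Aut^*(X)$ is finitely presented.
\end{corollary}

This applies, for instance, to the non-liftable Calabi--Yau varieties of R\"ossler--Schr\"oer \cite{RS22}, which are inseparable quotients of $A\times\PP^r$. For $X=S_1$ it gives one proof for Enriques and K3 surfaces, including K3 surfaces in characteristic $2$. See Corollaries \ref{cor:fujiki} and \ref{cor:lift} for varieties with a Fujiki relation and for the deformation of automorphisms.

\begin{remark}\label{rem:char0}
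Over $\mathbb{C}$, Theorem \ref{thm:main} follows from \cite[Theorems A and B]{Ser26} and Matsusaka's big theorem. The Lefschetz principle then gives all of characteristic $0$. Our contribution is the case of characteristic $p>0$. We do not prove that every Calabi--Yau variety has the Hermite property, so we do not prove the cone conjecture in general. We show that this property is all that is missing.
\end{remark}

\subsection*{Outline and notation}
We use the following conventions.
\begin{itemize}
\item $\Num(X)$ is the lattice of divisors modulo numerical equivalence. We write $\Amp(X)$ and $\Nef(X)$ for the ample and nef cones in $\Num(X)_\RR$.
\item For a convex cone $C$, the cone spanned by the rational points of $\overline{C}$ is $C^+$. The cone $\Nef^e(X)$ consists of the nef classes of effective $\RR$-divisors.
\item The Seshadri constant $\varepsilon(L;x)$ is the infimum of $L.C/\mult_xC$ over all curves $C$ through $x$.
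\item If $q=p^e$ and $I$ is an ideal, $I^{[q]}$ is generated by the $q$-th powers of its elements. On a smooth variety, $\Tr^e\colon \mathrm{Fr}^e_*\omega\to\omega$ is the trace of the $e$-th power of Frobenius.
\end{itemize}

The proof of Theorem \ref{thm: main} has two steps. First we show that a fixed multiple of every ample line bundle on $X$ is very ample. For this we carry Demailly's method \cite{Dem93}, in the algebraic form of Ein--Lazarsfeld--Nakamaye \cite{ELN96}, over to characteristic $p$. The polarizations of degree at most $d$ then give points of finitely many Chow varieties, all rational over one finitely generated field. If this field is finite, we are done; compare \cite{Cha16}.

Otherwise we must bound the heights of these points after a change of coordinates, and this is the main step. We spread $X$ out over a curve. A polarization has a largest and a smallest slope along the curve, and their difference controls the height. The Frobenius trace lets a section of large slope improve the smallest slope, at the cost of one canonical divisor. So the difference is bounded in terms of the canonical divisor of the total space, which is the same for all polarizations. The improvement of slopes is modelled on Viehweg's positivity argument \cite{Vie95} and its versions in characteristic $p$ \cite{Pat14,PZ19}.

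\section{Preparations}

\subsection{A uniform very ample multiple}
In this subsection, $X$ is a Calabi--Yau variety of dimension $n$ in characteristic $p>0$.

\begin{theorem}[Musta\c{t}\u{a}--Schwede \cite{MS14}]\label{thm:MS}
If $M$ is an ample line bundle on $X$ and $\varepsilon(M;x)>2n$ for all closed points $x$, then $\omega_X\otimes M$ is very ample.
\end{theorem}

For an ideal $\fa\subseteq\cO_X$, let $\Diff^j(\fa)$ be the ideal generated by the images of local sections of $\fa$ under differential operators of order at most $j$. Operators are meant in Grothendieck's sense, so divided powers of derivations are included. Then $\Diff^i(\Diff^j(\fa))\subseteq\Diff^{i+j}(\fa)$. If $\fa$ has order $\nu$ at a closed point, then $\Diff^j(\fa)$ has order $\max(\nu-j,0)$ there.

\begin{lemma}\label{lem:diff}
Let $H$ be very ample, and let $\fa\neq0$ be an ideal such that $\fa\otimes H^m$ is globally generated. Let $\mu\colon Y\to X$ be a projective birational morphism with $\Diff^j(\fa)\cO_Y=\cO_Y(-E)$ for a Cartier divisor $E$. Then $(m+2nj)\mu^*H-E$ is nef.
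\end{lemma}

\begin{proof}
Put $B=\omega_X\otimes H^{2n}\equiv 2nH$. Since $\Omega_X\otimes H^2$ is globally generated, so is
\[T_X\otimes B\cong \textstyle\bigwedge^{n-1}(\Omega_X\otimes H^2)\otimes H^2,\]
and so are its divided powers $\Gamma^i(T_X\otimes B)$. Let $\mathcal{D}$ be the vector bundle of differential operators $H^m\to H^m$ of order at most $j$. It is filtered with quotients $(\Sym^i\Omega_X)^\vee=\Gamma^iT_X$ for $0\le i\le j$. Hence $\mathcal{D}\otimes B^j$ is an iterated extension of the nef bundles $\Gamma^i(T_X\otimes B)\otimes B^{j-i}$, and is nef.

Applying operators to global generators of $\fa\otimes H^m$ gives a surjection from a direct sum of copies of $\mathcal{D}\otimes B^j$ onto $\Diff^j(\fa)\otimes H^m\otimes B^j$. So the line bundle $\mu^*(H^m\otimes B^j)(-E)$ is a quotient of a nef bundle.
\end{proof}

Put $\tau=8n+3$ and $\sigma=(4n^2)^n(\tau^n+1)+1$.

\begin{proposition}\label{prop:seshadri}
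Let $H$ be very ample. Suppose that $H^{\dim V}.V\ge\sigma$ for every subvariety $V\subseteq X$ of positive dimension. Then $\varepsilon(H;x)\ge 4n+1$ for all closed points $x$.
\end{proposition}

\begin{proof}
Put $\beta=1/(2n^2)$, and let $m$ be large and divisible. Let $\fa\subseteq\fm_x^{\tau m}$ be the base ideal of $H^0(X,\fm_x^{\tau m}\otimes H^m)$. For $0\le i\le n$, let $\fa_i=\Diff^{i\beta m}(\fa)$, with zero set $Z_i$. On the normalized blow-up $Y$ of $\fa_0\cdots\fa_n$, write $\fa_i\cO_Y=\cO_Y(-mF_i)$. We also write $H$ for its pullback to $Y$. We have $F_0\ge F_1\ge\dots\ge F_n\ge0$, and by Lemma \ref{lem:diff} the classes
\[M=H-F_0,\qquad M_i=2H-F_i\]
are nef. Counting conditions shows that, on the blow-up of $x$ with exceptional divisor $E$, the class $H-\tau E$ has volume at least $H^n-\tau^n>0$. By Fujita approximation, which holds in characteristic $p$ \cite{Tak07}, we may choose $m$ such that
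\begin{equation}\label{eq:deficit}
H^n-M^n\le\tau^n+1 .
\end{equation}

The ideal $\fa_n$ has order at least $(\tau-1)m$ at $x$. We claim that $x$ is an isolated point of $Z_n$. If not, the dimensions of $Z_0\supseteq\dots\supseteq Z_n$ at $x$ all lie between $1$ and $n-1$. Then, for some $i$, the sets $Z_i$ and $Z_{i+1}$ have a common irreducible component $V$ of dimension $v\ge1$. Consider the number
\[I=F_0.M_i^{n-v-1}.H^v .\]

Since $\Diff^{\beta m}(\fa_i)\subseteq\fa_{i+1}$, the ideal $\fa_i$ has order at least $\beta m$ along $V$. In $\cO_{X,V}$ it is primary to the maximal ideal, so its Samuel multiplicity $e$ is at least $(\beta m)^{n-v}$. As $M_i$ and $H$ are nef, $I$ can only decrease if we replace $F_0$ by the part of $F_i$ that maps onto $V$. This gives
\[I\ge \frac{e}{m^{n-v}}\,H^v.V\ge\beta^{n-v}\,H^v.V .\]

On the other hand, the differences $2H-M_i$, $M_i-2M$ and $H-M$ of nef classes are effective. Replacing one factor at a time, we find
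\[I=H.M_i^{n-v-1}.H^v-M.M_i^{n-v-1}.H^v\le 2^{n-v-1}(H^n-M^n).\]
With \eqref{eq:deficit} this yields $H^v.V<\sigma$, a contradiction. The claim follows.

So no curve $C$ through $x$ lies in $Z_n$. Apply Lemma \ref{lem:diff} to the blow-up of $\fa_n$, and intersect with the strict transform of $C$. We get $2m\,H.C\ge(\tau-1)m\mult_xC$, which is the assertion.
\end{proof}

\begin{corollary}\label{cor:veryample}
If $L$ is an ample line bundle on $X$, then $L^\sigma$ is very ample.
\end{corollary}

\begin{proof}
Let $m\ge 1$ be the least power of $2$ such that $\varepsilon(L^m;x)>2n$ for all $x$. Theorem \ref{thm:MS}, applied to $\omega_X^{-1}\otimes L^{m'}$, shows that $L^{m'}$ is very ample for all $m'\ge m$. If $m\ge\sigma$, then Proposition \ref{prop:seshadri} applies to $L^m$ and gives $\varepsilon(L^{m/2};x)>2n$ for all $x$. This contradicts the choice of $m$, so $m<\sigma$.
\end{proof}

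\subsection{Heights and orbits}\label{sec:heights}
Let $C$ be a smooth projective curve over an algebraically closed field $\kappa$, and let $F=\kappa(C)$. The \emph{height} of a point of $\PP^M(F)$ is the degree of the pullback of $\cO(1)$ to $C$. The height of a geometrically integral subvariety $Y\subseteq\PP^M_F$ of dimension $n$ is
\[h(Y)=\cO(1)^{n+1}.\overline{Y},\]
where $\overline{Y}$ is the closure of $Y$ in $\PP^M\times C$. It equals the height of the Chow point of $Y$: both count the points of $C$ over which $\overline{Y}$ meets a general linear subspace of codimension $n+1$.

Suppose that $k$ has characteristic $p>0$. Let $K\subseteq k$ be a finitely generated field with transcendence basis $t_1,\dots,t_s$ over $\FF_p$. Let $\kappa_j\subseteq k$ be the algebraic closure of $\FF_p(t_i: i\ne j)$. The compositum $F_j=\kappa_jK$ is the function field of a curve over $\kappa_j$.

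\begin{lemma}\label{lem:northcott}
Let $G=\GL_{M+1}$ act linearly on a projective space $\PP$, the action being defined over $\FF_p$. Let $S\subseteq\PP(K)$ and $h_0\ge0$. Suppose that, for each $j$, every point of $S$ lies in the $G(F_j)$-orbit of a point of $\PP(F_j)$ of height at most $h_0$. Then $S$ meets only finitely many $G(k)$-orbits.
\end{lemma}

\begin{proof}
By Rosenlicht's theorem \cite{Ros63} and noetherian induction, $\PP$ is a finite union of invariant locally closed subvarieties, on each of which the orbits are separated by finitely many invariant regular functions. All this is defined over a finite field $\FF_q$. On a finite open cover, these functions are quotients of homogeneous polynomials with constant coefficients. By invariance, their values at the points of $S$ are elements of $K\FF_q$ of bounded height in each $F_j$.

It remains to see that there are only finitely many such elements $y$. The degree of $y$ over $\FF_p(t_1,\dots,t_s)$ is bounded. All conjugates of $y$ have the same absolute height over $\kappa_j(t_j)$. Hence the coefficients of its minimal polynomial have bounded height in $\kappa_j(t_j)$ for each $j$. Their numerators and denominators therefore have bounded degree in every variable, which leaves finitely many possibilities.
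\end{proof}

\subsection{Convex cones}

\begin{theorem}[Looijenga {\cite[4.1, 4.14, 4.15]{Loo14}}]\label{thm:looijenga}
Let $\Lambda$ be a lattice and $C\subseteq\Lambda_\RR$ a nonempty open convex cone containing no line. Let $\Gamma\subseteq\GL(\Lambda)$ preserve $C$. Then $\Gamma$ has a rational polyhedral fundamental domain on $C^+$ if and only if it has finitely many orbits on the extreme points of the convex hull of $C\cap\Lambda$. In this case $\Gamma$ is finitely presented.
\end{theorem}

\begin{lemma}\label{lem:hermite}
Let $Y$ be a projective variety of dimension $n$, and let $d>0$. Suppose that every ample real class lies in a cone spanned by nonzero nef integral classes $N_1,\dots,N_s$ with $(\sum N_i)^n\le d$. Then $Y$ has the Hermite property. This holds in particular if the $\Aut(Y)$-translates of a rational polyhedral subcone of $\Nef(Y)$ cover $\Amp(Y)$.
\end{lemma}

\begin{proof}
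Write $\alpha=\sum t_iN_i$ with $t_1\ge t_i\ge0$ for all $i$. Then $\alpha^n\le t_1^nd$, and $\alpha-t_1N_1$ is nef. So $c=d^{-1/n}$ works.
\end{proof}

\section{The cone conjecture via heights}

Let $F=\kappa(C)$ be as in Section \ref{sec:heights}, of characteristic $p>0$. Calabi--Yau varieties over $F$ are assumed to be smooth and geometrically connected.

\begin{proposition}\label{prop:height}
Let $X$ be a Calabi--Yau variety of dimension $n$ over $F$ with $\omega_X^r\cong\cO_X$, and let $D\ge1$. There are an integer $\ell=\ell(n,r,D,p)>0$ and a constant $h_0=h_0(X,D)$ with the following property.

Let $X'$ be a Calabi--Yau variety over $F$ that is isomorphic to $X$ in codimension one. Let $H$ be very ample on $X'$ with $H^n\le D$. Then some basis of $H^0(X',H^\ell)$ embeds $X'$ as a subvariety of height at most $h_0$.
\end{proposition}

\begin{proof}
Fix a normal projective model $f\colon\cX\to C$ of $X$ and a point $P\in C$. Put $\Phi=f^*P$, and let $g$ be the genus of $C$. The divisor $rK_\cX$ is linearly equivalent to a vertical divisor. So there is an integer $h_X\ge0$ such that
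\begin{equation}\label{eq:hX}
r(h_X\Phi-K_\cX)\ \text{is linearly equivalent to an effective vertical divisor.}
\end{equation}
None of this depends on $(X',H)$.

Let $\cH$ be a Weil divisor on $\cX$ extending the transform of $H$. For $j>0$ and an integer $t$, let $R_j^t$ be the $F$-span of $H^0(\cX,j\cH-t\Phi)$ in $R_j=H^0(X',H^j)$. We have $R_j^t=R_j$ for $t\ll0$. Define
\[a=\sup\{t/j : R_j^t\text{ has no base point on }X'\},\qquad b=\sup\{t/j: R_j^t\ne0\}.\]
Then $-\infty<a\le b$, and intersecting with an ample divisor on $\cX$ shows that $b<\infty$. Put
\[N=2n+1,\qquad\gamma=\frac1{2D},\qquad t=\lfloor Na+\gamma(b-a)\rfloor-3 .\]
We prove the following three claims in turn.
\begin{enumerate}
\item The sections of $K_\cX+N\cH-t\Phi$ embed $X'$.
\item We have $b-a\le 2D(h_X+4)$.
\item The proposition holds.
\end{enumerate}

(1) Put $a'=a-1/N$. We first note that
\begin{equation}\label{eq:span}
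H^0(\cX,K_\cX+w\cH-\lceil a'w\rceil\Phi)\ \text{ spans }\ H^0(X',\omega_{X'}\otimes H^w)\quad\text{for } w\gg0 .
\end{equation}
Indeed, choose a base point free $R_{j_1}^{t_1}$ with $t_1/j_1>a'$. It defines a finite morphism, so $\bigoplus_{w\ge0}H^0(X',\omega_{X'}\otimes H^w)$ is a finite module over the algebra it generates. Hence the part of degree $w$ is spanned by sections of divisors $K_\cX+w\cH-t'\Phi$ with $t'\ge(t_1/j_1)w-O(1)$.

Choose a nonzero $s\in H^0(\cX,j\cH-t_s\Phi)$ with $t_s/j>b-1$. For $q=p^e$, put $u=\lfloor\gamma q/j\rfloor$ and $w=Nq-uj$. As $q\to\infty$, we have $w/q\to N-\gamma>2n$ and
\[\frac{ut_s+\lceil a'w\rceil-(q+2g)}{q}\longrightarrow\gamma\,\frac{t_s}{j}+(N-\gamma)a'-1>t .\]
Fix $q$ so large that the left side exceeds $t$, that \eqref{eq:span} holds, and that $w\ge2nq+n+1$. For
\[\xi\in H^0(\cX,K_\cX+w\cH-\lceil a'w\rceil\Phi),\qquad\varphi\in H^0(C,(q+2g)P),\]
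the product $s^u\varphi\xi$ is then a section of $K_\cX+q(N\cH-t\Phi)$. We take its trace on the smooth locus of $\cX$. As $\cX$ is normal, we obtain
\[\Tr^e(s^u\varphi\xi)\in H^0(\cX,K_\cX+N\cH-t\Phi).\]
We show that these sections embed $X'$.

Over a dense open subset $C^\circ\subseteq C\setminus\{P\}$, spread $X'$ out to a smooth projective family $\cX'$ that is isomorphic to $f^{-1}(C^\circ)$ in codimension one. After shrinking $C^\circ$, the transform of $\cH$ is a relatively very ample line bundle, again denoted by $H$. All our sections are regular on $\cX'$. Choose a general point $c\in C^\circ$. Then $s$ does not vanish identically on the fibre $X'_c$, and by \eqref{eq:span} the sections $\xi$ span $H^0(X'_c,\omega\otimes H^w)$. Being an embedding is an open condition on the fibres. So it suffices to show that the traces separate every subscheme $Z\subseteq X'_c$ of length two. Let $I\subseteq\cO_{\cX'}$ be the ideal of $Z$.

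The divisor of $s$ on $X'_c$ has degree at most $jD$ with respect to $H$. So $s^u$ has order at most $ujD\le q/2$ at every closed point $x\in X'_c$, and in particular $s^u\notin\fm_x^{[q]}$ in $\cO_{\cX',x}$. Therefore the $\cO_{\cX'}$-linear map
\[\mathrm{Fr}^e_*(\omega_{\cX'}\otimes H^w)\longrightarrow\omega_{\cX'}\otimes H^N,\qquad\eta\longmapsto\Tr^e(s^u\eta),\]
is surjective along $X'_c$. It sends $I^{[q]}(\omega_{\cX'}\otimes H^w)$ into $I(\omega_{\cX'}\otimes H^N)$. It remains to show that the products $\varphi\xi$ span $\omega_{\cX'}\otimes H^w$ modulo $I^{[q]}$ over $\kappa$.

Let $z$ be a uniformizer at $c$. Then $z^q\in I^{[q]}$, and by Riemann--Roch the $\varphi$ surject onto $\cO_{C,c}/(z^q)$. By Nakayama's lemma we may therefore work modulo $z$, that is, on $X'_c$. There $I^{[q]}$ contains $\fm_x^{nq}\fm_y^{nq}$, where $x$ and $y$ are the two points of $Z$, possibly equal. Since $H$ is very ample, the sections of $H^{2nq}$ surject onto the quotient by this ideal. Moreover, $\omega\otimes H^{w-2nq}$ is globally generated, because $\omega\otimes H^{n+1}$ is the determinant of the globally generated bundle of first principal parts of $H$. Multiplying by a section of $\omega\otimes H^{w-2nq}$ that vanishes at neither $x$ nor $y$ proves (1).

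(2) Take $r$-th powers of the sections in (1) and use \eqref{eq:hX}. This shows that $R_{rN}^{r(t-h_X)}$ has no base point. Hence
\[Na\ge t-h_X\ge Na+\gamma(b-a)-4-h_X ,\]
which is (2).

(3) The embedding in (1) has degree at most $N^nD$, so its image spans a projective space of dimension less than $N^nD+n$. Geometrically integral subvarieties of bounded degree in a fixed projective space form a bounded family \cite[6.11]{Kle71}, so they have bounded regularity. Thus there is a positive multiple $j_0$ of $r$, depending only on $n,r,D,p$, such that the forms of degree $j_0$ cut out the complete linear system of $(\omega_{X'}\otimes H^N)^{j_0}$. Put $\ell=Nj_0$ and $t_0=j_0(t-h_X)$. By \eqref{eq:hX}, we get $R_\ell^{t_0}=R_\ell$. By (2),
\begin{equation}\label{eq:gap}
\ell b-t_0\le j_0\bigl(N(b-a)+h_X+4\bigr)\le j_0(2ND+1)(h_X+4).
\end{equation}

Choose a basis of $R_\ell$ inside $H^0(\cX,\ell\cH-t_0\Phi)$, and let $Y\subseteq\PP^M_F$ be the image of $X'$. Let $A$ be the pullback of $\cO(1)$ to the normalized graph of $\cX\dashrightarrow\PP^M$. Then $A$ is nef, $A^{n+1}=h(Y)$ and $A^n.\Phi\le\ell^nD$. By Siu's inequality \cite[Theorem 2.2.15]{Laz04}, whose proof is independent of the characteristic, $A-\lambda\Phi$ is big for every rational $\lambda$ with
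\[0\le\lambda<\frac{h(Y)}{(n+1)\ell^nD}.\]
Pushing forward to $\cX$, we see that a multiple of $\ell\cH-(t_0+\lambda)\Phi$ has a nonzero section. So $t_0+\lambda\le\ell b$. Now \eqref{eq:gap} gives
\[h(Y)\le(n+1)\,\ell^nD\,j_0(2ND+1)(h_X+4).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Remark \ref{rem:char0}, we may assume that $k$ has characteristic $p>0$. The first assertion is the case $X'=X$ of the second. Choose a finitely generated field $K\subseteq k$ and a model $X_K$ such that $\Pic(X_K)\to\Num(X)$ is surjective.

Let $(X',L')$ be a pair as in the theorem. Any birational map $X\dashrightarrow X'$ is an isomorphism in codimension one. Indeed, a nowhere vanishing pluricanonical form on $X'$ pulls back to a regular, hence nowhere vanishing, form on $X$. On the normalized graph, its zero divisor is supported exactly on the exceptional divisors of either projection, so the two sets of exceptional divisors agree.

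The resulting isomorphism $\Pic(X)\cong\Pic(X')$ respects algebraic equivalence, hence also numerical equivalence. So $L'$ is the class of the transform of a line bundle $L$ on $X_K$. Then $\Proj\bigoplus_jH^0(X_K,L^j)$ is a model of $(X',L')$ over $K$, isomorphic to $X_K$ in codimension one.

By Corollary \ref{cor:veryample}, the transform $H$ of $L^\sigma$ is very ample, and $H^n\le D:=\sigma^nd$. Let $\ell$ be as in Proposition \ref{prop:height}. Embed $X'$ in $\PP^M$ by a $K$-basis of the sections of $H^\ell$. The degree of the image and the number $M$ are bounded, so we may assume that they are fixed. The Chow points of all these embeddings form a set $S$ of $K$-points of one projective space with a linear action of $\GL_{M+1}$.

Apply Proposition \ref{prop:height} over each of the fields $F_j$ of Section \ref{sec:heights}. It shows that $S$ satisfies the hypothesis of Lemma \ref{lem:northcott}. Hence the embedded varieties fall into finitely many projective equivalence classes. A projective equivalence identifies the classes $\ell\sigma L'$, and therefore the classes $L'$.
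\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Let $L\in\Num(X)$ be ample. The set $G_XL$ consists of ample classes of the same degree. By Theorem \ref{thm:main}, it is a finite union of $\Aut^*(X)$-orbits. The stabilizer of $L$ in $G_X$ is finite, since it preserves the lattice and the compact set $\Nef(X)\cap(L-\Nef(X))$, which has nonempty interior. So $\Aut^*(X)$ has finite index in $G_X$.

Lemma \ref{lem:hermite} shows that (a) implies (b). Assume (b), and let $L\in\Num(X)$ be ample with $L^n>c^{-n}$. Then $L-\lambda N$ is nef for some nonzero nef integral class $N$ and some $\lambda>1$. So $L-N$ and $L+N$ are both ample, and $L$ is not an extreme point of the convex hull of $\Amp(X)\cap\Num(X)$. Thus all extreme points have degree at most $c^{-n}$. They form finitely many orbits by Theorem \ref{thm:main}, and Theorem \ref{thm:looijenga} gives (a).
\end{proof}

For complex hyperk\"ahler manifolds, the next statement was deduced from the Torelli theorem by Markman--Yoshioka \cite{MY15}; see also \cite{AV17}. The lattice argument goes back to Sterk \cite{Ste85}.

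\begin{corollary}\label{cor:fujiki}
Let $X$ be a Calabi--Yau variety. Suppose that $\Num(X)$ carries an integral bilinear form $\langle\,,\rangle$ of signature $(1,\rho-1)$ such that $\alpha^n$ is a constant multiple of $\langle\alpha,\alpha\rangle^{n/2}$ on $\Nef(X)$. Suppose that $\Nef(X)$ is cut out of the closure of a positive cone $\mathcal{P}$ by inequalities $\langle w,\cdot\rangle\ge0$, with $w\in\Num(X)$ and $-B\le\langle w,w\rangle<0$ for a fixed $B$. Then $\Aut^*(X)$ has a rational polyhedral fundamental domain on $\Nef^+(X)$.
\end{corollary}

\begin{proof}
By reduction theory \cite[Chapter II]{AMRT}, there is a cone $\Pi\subseteq\overline{\mathcal{P}}$ of full dimension, spanned by integral classes $v_1,\dots,v_s$, whose translates under $O^+(\Num(X))$ cover $\mathcal{P}$. Let $w$ be any integral class with $-B\le\langle w,w\rangle<0$ such that $w^\perp$ meets the interior of $\Pi$. Then the integers $\langle w,v_i\rangle$ take both signs. The reflection $s_w$ preserves $\overline{\mathcal{P}}$, so $\langle s_wv_i,v_j\rangle\ge0$. If $\langle w,v_i\rangle$ and $\langle w,v_j\rangle$ have opposite signs, this gives
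\[2\,|\langle w,v_i\rangle|\,|\langle w,v_j\rangle|\le B\,\langle v_i,v_j\rangle .\]
So all $\langle w,v_i\rangle$ are bounded, and there are finitely many such $w$.

Their hyperplanes cut $\Pi$ into finitely many rational polyhedral cones of full dimension. Every ample class lies in a translate of one of them. The interior of this translate meets $\Amp(X)$ and none of the hyperplanes defining $\Nef(X)$, so the translate lies in $\Nef(X)$. The sum of its generators has bounded square, hence bounded degree. Now apply Lemma \ref{lem:hermite} and Theorem \ref{thm:cone}.
\end{proof}

Over $\mathbb{C}$, descent of the cone conjecture to quotients by finite groups was studied by Gachet \cite{Gac25}. In the next statement the morphism need not be Galois or separable, and $Y$ need not be Calabi--Yau.

\begin{corollary}\label{cor:descent}
Let $\pi\colon Y\to X$ be a finite surjective morphism from a smooth projective variety with the Hermite property to a Calabi--Yau variety. Then $\Aut^*(X)$ has a rational polyhedral fundamental domain on $\Nef^+(X)$. If $\Nef^e(Y)=\Nef^+(Y)$, then also $\Nef^e(X)=\Nef^+(X)$.
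\end{corollary}

\begin{proof}
The morphism $\pi$ is flat, so both $\pi^*$ and $\pi_*$ preserve integral, nef and effective classes. Also $\pi_*\pi^*$ is multiplication by $\delta=\deg\pi$. This proves the last assertion.

Let $\alpha$ be ample on $X$. There is a nonzero nef integral class $N$ on $Y$ such that $\pi^*\alpha-c(\delta\alpha^n)^{1/n}N$ is nef. Then $\delta\alpha-c(\delta\alpha^n)^{1/n}\pi_*N$ is nef. The class $\pi_*N$ is nonzero, because $\pi_*N.\alpha^{n-1}=N.(\pi^*\alpha)^{n-1}>0$. So $X$ has the Hermite property, and Theorem \ref{thm:cone} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quotients}]
For each factor of $Y$ we have $\Nef^e=\Nef^+$, and this cone has a rational polyhedral fundamental domain. For $A$ this is \cite{PS12}. For $Z$ the nef cone is spanned by finitely many globally generated line bundles. For $S_i$ the equality of cones is standard. The nef cone of $S_i$ is cut out of the closed positive cone by $(-2)$-curves, so Corollary \ref{cor:fujiki} applies with $B=2$.

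At most one factor has a nontrivial Albanese variety. Hence $\Num(Y)$ is the direct sum of the lattices of the factors, and $\Nef(Y)$, $\Nef^+(Y)$ and $\Nef^e(Y)$ decompose accordingly. By Lemma \ref{lem:hermite}, $Y$ has the Hermite property. We conclude with Corollary \ref{cor:descent} and Theorem \ref{thm:looijenga}.
\end{proof}

Finally, automorphisms deform, up to finite index, whenever the numerical lattice allows it. This extends the lifting of automorphisms of K3 surfaces used in \cite{LM18} to any dimension, and to deformations in equal characteristic $p$.

\begin{corollary}\label{cor:lift}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field. Let $\cX/R$ be smooth and projective, with Calabi--Yau geometric fibres $X_{\bar\eta}$ and $X_0$. Let $\Gamma\subseteq\Aut^*(X_0)$ be the stabilizer of the sublattice $\Num(X_{\bar\eta})$. Then the elements of $\Gamma$ induced by automorphisms of $\cX$ over finite extensions of $R$ form a subgroup $\Gamma'$ of finite index.
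\end{corollary}

\begin{proof}
Let $L$ be a relatively ample class. The classes in $\Gamma L$ are ample on $X_0$, hence on $X_{\bar\eta}$, and they all have the same degree. By Theorem \ref{thm:main}, they lie in finitely many $\Aut(X_{\bar\eta})$-orbits. As $\omega_{X_0}$ is torsion, $X_0$ is not ruled. By Matsusaka--Mumford \cite{MM64}, an automorphism of $X_{\bar\eta}$ that takes one relatively ample class to another therefore extends to $\cX$ over a finite extension of $R$. So $\Gamma'$ has finitely many orbits on $\Gamma L$. Since the stabilizer of $L$ in $\Gamma$ is finite, the claim follows.
\end{proof}

\end{document}
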